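\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Soliton resolution with massless vacua]{Soliton resolution for 1D scalar field equations with massless vacua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for all bounded solutions of scalar field equations on the line whose vacua are degenerate minima of the potential. No smallness, symmetry or spectral assumption is made, and the convergence holds for all large times. For the potential $(1-\phi^2)^4$ the result covers every finite energy solution. If only one end of a kink is degenerate, as in the $\phi^8$ model, we obtain local convergence to a kink for data of any size. The proof combines an almost convexity property of the stress-energy tensor with a rigidity theorem in which the roles of space and time are exchanged.
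\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper concerns large real-valued solutions to the scalar field equation
\begin{equation}\label{eq}
(\partial_t^2-\partial_x^2)\phi=-W'(\phi),\qquad (t,x)\in\R\times\R.
\end{equation}
The equation is invariant under translations and Lorentz transformations, and it conserves the integral of the energy density $e=\frac12(\phi_t^2+\phi_x^2)+W(\phi)$.

We take $W\in C^2(\R)$ and fix a finite set $\V$ of \emph{vacua}, at which $W=W'=0$. Each $\omega\in\V$ is assumed to be of one of two types:
\begin{itemize}
\item \emph{massive}: $W''(\omega)>0$ and $W$ is $C^3$ near $\omega$. We then put $q=1$.
\item \emph{massless}: $W''(\omega+s)=(1+o(1))\,c_\omega q|s|^{q-1}$ as $s\to0$, where $c_\omega>0$, and $q>1$ may depend on $\omega$.
\end{itemize}
Away from $\V$ the potential may change sign. Let $V$ be a continuous function that equals $W$ near $\V$ and is positive outside $\V$, and set $n=\frac12(\phi_t^2+\phi_x^2)+V(\phi)$. We call a solution \emph{bounded} on a time interval $J$ if
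\begin{equation}\label{bounded}
\sup_{t\in J}\Bigl(\|\phi(t)\|_{L^\infty}+\int_\R n(t,x)\ud x\Bigr)<\infty.
\end{equation}
Such a solution has limits $\omega_\pm\in\V$ as $x\to\pm\infty$, independent of $t$. If $W\ge0$ is a non-constant polynomial with zero set $\V$, one can take $V=W$. In that case \emph{every} finite energy solution is global and bounded, since $\int|\phi_x|\sqrt{2W(\phi)}\ud x$ is at most the energy.

A \emph{soliton} is a non-constant solution of $H''=W'(H)$ with $H(\pm\infty)\in\V$. It satisfies $(H')^2=2W(H)$, and it is either a monotone kink or a lump returning to its initial vacuum. Up to translation, at most two solitons leave each vacuum. For $|v|<1$ and $\gamma=(1-v^2)^{-1/2}$, the traveling wave $H(\gamma(x-vt))$ has energy $\gamma M(H)$, where $M(H)=\int(H')^2$.

\medskip

The soliton resolution conjecture predicts that bounded solutions split into traveling solitons and radiation. Our main result proves it when the vacua are massless.

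\begin{theorem}\label{thm:main}
Assume that all vacua are massless, and let $\phi$ be a solution to \eqref{eq} that is bounded on $[0,\infty)$. Then there exist an integer $N\ge0$, solitons $H_1,\dots,H_N$, velocities $-1<v_1\le\dots\le v_N<1$, and $C^1$ functions $y_j$ with
\[
y_j'(t)\to v_j,\qquad y_{j+1}(t)-y_j(t)\to\infty,
\]
such that, with $\gamma_j=(1-v_j^2)^{-1/2}$, the remainder $r$ in
\[
\phi(t,x)=\omega_-+\sum_{j=1}^N\Bigl(H_j\bigl(\gamma_j(x-y_j(t))\bigr)-H_j(-\infty)\Bigr)+r(t,x)
\]
has the following properties as $t\to\infty$.
\begin{enumerate}
\item[(i)] $\|r(t)\|_{L^\infty(\R)}\to0$.
\item[(ii)] $\int_{|x|\le bt}(r_t^2+r_x^2)\ud x\to0$ for every $b<1$.
\item[(iii)] $\int_\R(r_t+\sgn(x)r_x)^2\ud x\to0$ and $\int_\R W(\phi)\ud x\to\sum_j M(H_j)/(2\gamma_j)$.
\end{enumerate}
If $N\ge1$, then $H_1(-\infty)=\omega_-$, $H_j(+\infty)=H_{j+1}(-\infty)$ and $H_N(+\infty)=\omega_+$.
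\end{theorem}

Thus all energy not carried by the solitons leaves at the speed of light as a purely outgoing wave. The remainder cannot be replaced by a free wave. Indeed, by (i) the translates $r_x(t,\cdot\pm t)$ tend weakly to zero, so a free wave asymptotic to $r$ in the energy norm is constant.

For $W=(1-\phi^2)^4$, Theorem~\ref{thm:main} describes all finite energy solutions. It also applies to unstable solitons. Consider
\begin{equation}\label{quad}
(\partial_t^2-\partial_x^2)\phi+|\phi|^{q-1}\phi=\phi^2,\qquad 1<q<2,
\end{equation}
with $\V=\{0\}$. Its only soliton, up to translation, is a positive lump $Q$. A global solution that stays close to the translates of $(Q,0)$ in $(\dot H^1\cap L^{q+1})\times L^2$ is bounded and has $N=1$. Hence it converges locally to a traveling soliton, with no parity assumption. For $q=1$ and even solutions, the corresponding statement is the theorem of Li and L\"uhrmann \cite{LL}.

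\medskip

A single massless end is enough to control the soliton next to it.

\begin{theorem}\label{thm:one}
Let $\phi$ be a solution to \eqref{eq} that is bounded on $[0,\infty)$. Assume that $\omega_-$ is massless; the other vacua may be of either type. Then either $\|\phi(t)-\omega_-\|_{L^\infty}\to0$, or there exist a soliton $H$ with $H(-\infty)=\omega_-$, a velocity $v\in(-1,1)$, and a $C^1$ function $y$ with $y'(t)\to v$, such that for every bounded interval $I$,
\[
\lim_{t\to\infty}\bigl\|(\phi,\phi_t)(t,y(t)+\cdot)-\bigl(H(\gamma\,\cdot),-v\gamma H'(\gamma\,\cdot)\bigr)\bigr\|_{H^1(I)\times L^2(I)}=0.
\]
\end{theorem}

For example, let $W=\phi^4(1-\phi^2)^2$ be the $\phi^8$ potential and let $K$ be its kink from $0$ to $1$. Every finite energy solution with $(\omega_-,\omega_+)=(0,1)$ converges locally to a traveling copy of $K$ or of $-K$. The second case requires energy at least $3M(K)$. So $K$ is asymptotically stable among all solutions in its sector with energy below $3M(K)$.

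We do not settle the case in which all vacua are massive. In particular, asymptotic stability without symmetry for \eqref{quad} with $q=1$, and for the $\phi^4$ kink, is not proved here. Sections~\ref{sec:convex} and~\ref{sec:limits} apply to these models, but Sections~\ref{sec:tail} and~\ref{sec:rigidity} need $q>1$. Some restriction is necessary, since the sine-Gordon breather violates the conclusion of Theorem~\ref{thm:main}.

\subsection{Previous works}

Most results on \eqref{eq} concern small perturbations of one soliton with massive vacua. Local asymptotic stability was obtained by virial methods in \cite{KMM17,KMM22,KMMV,LL}, under parity or spectral conditions. For long-time and global estimates in the presence of internal modes or threshold resonances, see \cite{DM,PP,CDKP,CLY}. Solutions with energy slightly above that of the soliton were classified in \cite{KNS}, for even data and powers $p>5$. Kink-antikink pairs at the threshold energy were studied in \cite{JKL}.

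On the line, soliton resolution is known for the sine-Gordon equation by inverse scattering \cite{CLL}, and for the damped Klein-Gordon equation \cite{CMY}. For energy-critical wave equations under rotational symmetry we refer to \cite{DKM,JL}.

Kinks with massless vacua have algebraic tails. They go back at least to \cite{Lohe}, and their long-range forces are computed formally in \cite{Manton}. For the defocusing power nonlinearity, which has no solitons, Lindblad and Tao \cite{LT} proved averaged decay in $L^\infty$ and noted that it excludes linear scattering. Wei and Yang \cite{WY} proved pointwise decay. We know of no earlier proof of soliton resolution on the line for a polynomial potential that admits solitons, nor of asymptotic stability for a kink of \eqref{eq} with a massless end.

Several ideas below are borrowed. The scheme of compactness followed by rigidity is that of Martel and Merle \cite{MM}, and the role of non-radiative solutions comes from \cite{DKM}; see also \cite{KK}. The use of convexity with summable errors to obtain asymptotic velocities is familiar from $N$-body scattering \cite{Der}. Treating $x$ as the evolution variable is standard in the study of breathers \cite{GGSZ}. The one substantial result that we quote is the Liouville theorem of Merle and Zaag \cite{MZ} for the \emph{focusing} wave equation.

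\subsection{Overview of the proof}

In one space dimension the stress-energy tensor is the Hessian of a scalar function $\Psi$, the analogue of the Airy stress function. In Section~\ref{sec:convex} we show that along a timelike segment of length $T$, the function $\Psi$ is convex up to an error $T^{1-\sigma}$. The proof is a comparison argument. At a point where a flat barrier touches $\Psi$ the energy is small, and there the stress is almost positive.

In Section~\ref{sec:limits} we deduce that every limit of translates of $\phi$ at late times is non-radiative. No averaging in time is involved, which is why our results hold for all large times.

The next two sections classify non-radiative solutions with a massless end. In Section~\ref{sec:tail} a virial estimate shows that their tail decays at the scale-invariant rate $x^{-2/(q-1)}$. With $-x$ as time, the tail then solves a perturbed focusing wave equation and obeys the self-similar bound. In Section~\ref{sec:rigidity} the theorem of Merle and Zaag identifies its scaling limits, and a maximum principle for the ratio of its derivatives shows that it is exactly static. Section~\ref{sec:conclusion} concludes the proofs.

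\subsection{Notation and preliminaries}

We write $z=(t,x)$, $\nabla=(\partial_t,\partial_x)$, $\Box=\partial_t^2-\partial_x^2$, $\Delta=\partial_t^2+\partial_x^2$, and
\[
D_w^2=\partial_t^2+2w\partial_t\partial_x+w^2\partial_x^2 ,
\]
also when $w$ depends on $z$. Constants may depend on $W$ and on the bound \eqref{bounded}.

\medskip
\noindent{\it Parameters.} Fix $\theta\in(0,\frac12)$ with $\theta(q+1)>1$ for every massless vacuum. Fix $\rho>0$ so small that the intervals $[\omega-3\rho,\omega+3\rho]$, $\omega\in\V$, are disjoint, and that for $s=\omega+u$ with $0<|u|\le3\rho$,
\[
V(s)=W(s)\simeq|u|^{q+1},\qquad W''(s)>0,\qquad\text{and}\quad \theta uW'(s)-W(s)\gtrsim W(s)\ \text{ if $\omega$ is massless}.
\]

\medskip
\noindent{\it The stress potential.} Solutions are distributional solutions with $(\phi,\phi_t)$ continuous in time with values in $H^1_{\rm loc}\times L^2_{\rm loc}$. Along characteristics,
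\begin{equation}\label{char}
(\partial_t\mp\partial_x)(\phi_t\pm\phi_x)=-W'(\phi).
\end{equation}
It follows that a continuous distributional solution on $\R^2$ with $\nabla\phi\in L^2_{\rm loc}$ is a solution in every Lorentz frame. It also follows that the local conservation laws of energy and momentum hold. These laws are the compatibility conditions for the system
\[
\Psi_{tt}=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi),\qquad \Psi_{tx}=\phi_t\phi_x,\qquad \Psi_{xx}=e,
\]
which therefore defines a $C^1$ function $\Psi$, up to an affine function. It transforms as a scalar under Lorentz transformations, and
\begin{equation}\label{traces}
\Delta\Psi=|\nabla\phi|^2,\qquad \Box\Psi=-2W(\phi),\qquad D_{\pm1}^2\Psi=(\phi_t\pm\phi_x)^2.
\end{equation}

\medskip
\noindent{\it Virial identity.} Let $u=\phi-\omega$. Since $\frac12\Box(u^2)=u_t^2-u_x^2-uW'(\phi)$, we have for all $\vartheta$ and $w$
\begin{equation}\label{virial}
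\begin{split}
D_w^2\Psi-\tfrac\vartheta2(1-w^2)\Box(u^2)&=(\tfrac12-\vartheta)(u_t+wu_x)^2+(\tfrac12+\vartheta)(u_x+wu_t)^2\\
&\quad+(1-w^2)\bigl(\vartheta uW'(\phi)-W(\phi)\bigr).
\end{split}
\end{equation}
In particular, if $\omega$ is massless, $|u|\le3\rho$ and $|w|<1$, then
\begin{equation}\label{positive}
D_w^2\Psi-\tfrac\theta2(1-w^2)\Box(u^2)\gtrsim(1-|w|)^2e.
\end{equation}

\begin{lemma}\label{lem:small}
For a bounded solution there are $\eps_0>0$ and $L_0,C_0\ge1$ such that the following holds for every interval $I$.
\begin{enumerate}
\item[(a)] Suppose $\eps:=\int_In(t_0)\le\eps_0$, and let $I(t)$ be $I$ shortened by $|t-t_0|$ at each finite end. There is a vacuum $\omega$ such that, as long as $|I(t)|\ge1$,
\[
\int_{I(t)}n(t)\le\eps,\qquad \|\phi(t)-\omega\|_{L^\infty(I(t))}\lesssim\eps^{1/(q+1)}.
\]
\item[(b)] If $|I|\ge L_0$, then $\int_In\le\int_I(e+C_0\phi_x^2)$ at every time.
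\end{enumerate}
\end{lemma}

\begin{proof}
On a unit interval with $\int n\le\eps$, the oscillation of $\phi$ is at most $\sqrt{2\eps}$, and $V(\phi)\le\eps$ at some point. So the first bound in (a) implies the second. While $\phi$ stays near $\omega$ we have $n=e$, and the outgoing energy flux through the null sides is nonnegative. A continuity argument gives (a).

The set where $\dist(\phi,\V)\ge\rho$ has bounded measure, so $\int_I(n-e)\le C$. If this integral is not zero, then $\dist(\phi,\V)>3\rho$ at some point of $I$. For $L_0$ large, $I$ also contains a point within bounded distance at which $\dist(\phi,\V)<\rho$. Hence $\int_I\phi_x^2\gtrsim1$, which proves (b).
\end{proof}

By (a), both $\phi(t,x)$ and $\nabla\Psi(t,x)$ have limits as $x\to\pm\infty$ that do not depend on $t$. We normalize $\nabla\Psi(t,+\infty)=0$. Then $\Psi$ is globally Lipschitz. For a solution that is bounded on $[0,\infty)$, part (a) also gives
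\begin{equation}\label{exterior}
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x|\ge t+R}n(t,x)\ud x=0.
\end{equation}

\section{Almost convexity of the stress potential}\label{sec:convex}

In this section and the next, the vacua may be of either type.

\begin{proposition}\label{prop:convex}
There is $\sigma=\sigma(W)\in(0,1)$ with the following property. Let $\phi$ be bounded on $[t_1,t_2]$, where $T=t_2-t_1\ge1$, and let $|v|\le1$, $X\in\R$. Then on $[t_1,t_2]$ the function $t\mapsto\Psi(t,X+vt)$ exceeds its chord by at most $C_vT^{1-\sigma}$.
\end{proposition}

\begin{proof}
For $|v|=1$ the function is convex by \eqref{traces}. Let $|v|<1$, and allow constants to depend on $v$. Since $\Psi$ is Lipschitz, we may assume that $T$ is large.

Put $\kappa=(1-|v|)/C_0$ and $A=1-v^2+\kappa$. Let $F(t,y)$ be $\Psi(t,X+vt+\sqrt A\,y)$ minus the chord, so that $F$ is Lipschitz and $F(t_1,0)=F(t_2,0)=0$. We work in the coordinates $(t,y)$, in which
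\begin{equation}\label{subharmonic}
\Delta F=D_v^2\Psi+Ae=\phi_t^2+\phi_x^2+2v\phi_t\phi_x+\kappa e\ge\kappa(e+C_0\phi_x^2).
\end{equation}
Let $\beta$ be the minimum of $\frac12$ and of the numbers $\frac2{q+1}$ over all vacua, and let $\ell=T^{2/(4+\beta)}$. Set $G=\eta_\ell*F$, where $\eta_\ell$ is a standard radially nonincreasing mollifier supported in the disc of radius $\ell$. For a constant $K$ to be chosen, the function
\[
\widetilde G(t,y)=G(t,y)-\ell^{-2}y^2+K\ell^{-2-\beta}(t-t_1)(t-t_2)
\]
attains its maximum over $[t_1+\ell,t_2-\ell]\times\R$ at some point $z_0=(t_0,y_0)$. We claim that, for suitable large constants $\Lambda$ and $K$, the time $t_0$ is within $2\Lambda\ell$ of $t_1$ or $t_2$. Suppose that it is not.

\medskip
\noindent{\it Step 1: The energy near $z_0$ is small.} Write $B_s$ for the disc of radius $s$ about $z_0$. The mean of $\widetilde G$ over $\partial B_{\Lambda\ell}$ is at most $\widetilde G(z_0)$, and $\Delta\widetilde G\ge\Delta G-2\ell^{-2}$. Green's formula gives
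\[
\iint k\,\Delta F\le\pi\Lambda^2,\qquad k=\eta_\ell*\log_+\frac{\Lambda\ell}{|\cdot-z_0|}.
\]
The weight $k$ is radially nonincreasing about $z_0$. It satisfies $|\nabla k|\lesssim\ell^{-1}$, and $k\gtrsim1$ on $B_{\Lambda\ell/2}$.

For fixed $t$, apply Lemma~\ref{lem:small}(b) to the superlevel intervals of $k(t,\cdot)$. Those that are too short correspond to a range of levels of size $O(\ell^{-1})$. Therefore
\[
\int kn\ud y\le\int k(e+C_0\phi_x^2)\ud y+C\ell^{-1}.
\]
Integrating in time and using \eqref{subharmonic}, we obtain
\begin{equation}\label{disc}
\iint_{B_{\Lambda\ell/2}}n\le C_\Lambda,
\end{equation}
with a constant independent of $K$. So there is a time $t'$ with $|t'-t_0|\le\ell$ and $\int_{|y-y_0|\le\Lambda\ell/4}n(t')\lesssim\ell^{-1}$. Fix $\Lambda$ so large that Lemma~\ref{lem:small}(a), applied to this interval, covers $B_\ell$. Then for some vacuum $\omega$, the function $u=\phi-\omega$ satisfies $|u|\lesssim\ell^{-1/(q+1)}$ on $B_\ell$.

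\medskip
\noindent{\it Step 2: The stress near $z_0$ is almost positive.} By \eqref{virial} with $\vartheta=\frac12$,
\[
F_{tt}=D_v^2\Psi\ge\tfrac14(1-v^2)\Box(u^2)+(1-v^2)\bigl(\tfrac12uW'(\phi)-W(\phi)\bigr)\quad\text{on }B_\ell.
\]
The last term is nonnegative if $\omega$ is massless. It is $O(|u|^3)=O(\ell^{-1/2}n)$ if $\omega$ is massive. We convolve with $\eta_\ell$, move $\Box$ onto $\eta_\ell$, and use \eqref{disc}. This yields
\[
G_{tt}(z_0)\ge-C\ell^{-2}\sup_{B_\ell}u^2-C\ell^{-5/2}\ge-C\ell^{-2-\beta},
\]
with $C$ independent of $K$. On the other hand, $G_{tt}(z_0)\le-2K\ell^{-2-\beta}$ at an interior maximum. Choosing $K>C$ proves the claim.

\medskip
Since $F$ is Lipschitz, the claim gives $\widetilde G(z_0)\le C\ell+C|y_0|-\ell^{-2}y_0^2\lesssim\ell^2$. Hence, for all $t\in[t_1,t_2]$,
\[
F(t,0)\lesssim\ell^2+\ell^{-2-\beta}T^2=2T^{4/(4+\beta)}.
\]
The proposition follows with $\sigma=\beta/(4+\beta)$.
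\end{proof}

For fixed $|v|\le1$, define the forward and backward slopes
\[
S_R^\pm(z)=\pm R^{-1}\bigl(\Psi(z\pm R(1,v))-\Psi(z)\bigr).
\]
For $1\le R\le R'$, and as long as the segments lie in the time interval considered,
\begin{equation}\label{slopes}
S_{R'}^--CR^{-\sigma}\le S_R^-\le S_R^++CR^{-\sigma},\qquad S_R^+\le S_{R'}^++CR^{-\sigma}.
\end{equation}
For $R'\le2R$ this is Proposition~\ref{prop:convex}. The general case follows by summing over dyadic scales.

\begin{corollary}\label{cor:measure}
Let $\phi$ be bounded on $[0,\infty)$. Then $h(v)=\lim_{t\to\infty}\Psi(t,vt)/t$ exists locally uniformly in $v\in\R$, and $\mu=h''$ is a finite nonnegative measure supported in $[-1,1]$. For $\chi\in C_c(\{t>0\})$, as $\lambda\to\infty$,
\begin{equation}\label{weak}
\frac1\lambda\iint\chi\Bigl(\frac z\lambda\Bigr)(\Psi_{tt},\Psi_{tx},\Psi_{xx})\ud z\to\iint\chi(t,vt)\,(v^2,-v,1)\ud\mu(v)\ud t.
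\end{equation}
For $\zeta\in C_c^\infty(\R)$, as $t\to\infty$,
\begin{equation}\label{fixed}
\int\zeta\Bigl(\frac xt\Bigr)(\phi_t\phi_x,e)\ud x\to\int\zeta(v)(-v,1)\ud\mu(v).
\end{equation}
\end{corollary}

\begin{proof}
For $|v|\le1$ the limit exists by the last inequality in \eqref{slopes}. For $\pm v>1$ it exists and is affine in $v$ by \eqref{exterior}. Since $\Psi$ is Lipschitz, $\lambda^{-1}\Psi(\lambda z)\to t\,h(x/t)$ locally uniformly. The Hessians are locally bounded as measures, which gives \eqref{weak}. Moreover $\Delta\Psi\ge0$ gives $\mu\ge0$.

By the conservation laws, the left side of \eqref{fixed} has time derivative $O(1/t)$. Its averages over $[\lambda,(1+\eps)\lambda]$ converge by \eqref{weak}, and \eqref{fixed} follows.
\end{proof}

\section{Limits at late times are non-radiative}\label{sec:limits}

Let $|v|<1$. We call a solution $U$ that is bounded on $\R$ \emph{non-radiative with velocity $v$} if its stress potential satisfies, for some constant $h_0$,
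\begin{equation}\label{nonrad}
\Psi_U(z+R(1,v))-\Psi_U(z)=h_0R+O(R^{1-\sigma})\quad\text{uniformly in }z\in\R^2,\ R\ge1.
\end{equation}

\begin{proposition}\label{prop:limits}
Let $\phi$ be bounded on $[0,\infty)$, and let $z_k=(t_k,x_k)$ with $t_k\to\infty$. Along a subsequence, $x_k/t_k\to v\in[-\infty,\infty]$, and $\phi_k=\phi(z_k+\cdot)$ converges locally uniformly to a solution $U$ that is bounded on $\R$.

If $|v|\ge1$, then $U$ is a constant vacuum. If $|v|<1$, then $U$ is non-radiative with velocity $v$, and $(\phi_k,\partial_t\phi_k)(t)\to(U,U_t)(t)$ in $H^1_{\rm loc}\times L^2_{\rm loc}$ for every $t$.
\end{proposition}

\begin{proof}
By \eqref{bounded}, the $\phi_k$ are uniformly bounded and uniformly H\"older continuous. So a subsequence converges, and the limit is a bounded solution by Fatou's lemma. We may also assume that $\Psi(z_k+\cdot)-\Psi(z_k)\to\widetilde\Psi$ locally uniformly. The case $|v|>1$ follows from \eqref{exterior}, so let $|v|\le1$.

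Fix $z=(t,x)$ and apply \eqref{slopes} at the point $z_k+z$. Forward in time, $S_{R'}^+\to h(v)$ as $R'\to\infty$. Backward in time, take $R'=t_k+t$, so that the segment ends at time zero, at distance $o(t_k)$ from the origin. Since $\Psi(z_k+z)=t_kh(v)+o(t_k)$, we get $S_{R'}^-\to h(v)$ as $k\to\infty$. Thus \eqref{slopes} gives $S_R^+(z_k+z)=h(v)+O(R^{-\sigma})+o(1)$, and in the limit
\begin{equation}\label{tilde}
\widetilde\Psi(z+R(1,v))-\widetilde\Psi(z)=h(v)R+O(R^{1-\sigma}).
\end{equation}

By \eqref{traces} and weak lower semicontinuity,
\begin{equation}\label{defect}
\Box\widetilde\Psi=-2W(U),\qquad D_{\pm1}^2\widetilde\Psi\ge(U_t\pm U_x)^2.
\end{equation}
We use the following elementary fact: a convex function of one variable whose centered second differences of step $R$ are $o(R)$ is affine.

If $|v|=1$, this fact with \eqref{tilde} and \eqref{defect} gives $U_t+vU_x=0$. Then $W'(U)=-\Box U=0$. Since vacua are isolated critical points of $W$, the solution $U$ is a constant vacuum.

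If $|v|<1$, then \eqref{defect} shows that $\widetilde\Psi-\Psi_U=k_+(x+t)+k_-(x-t)$ with $k_\pm$ convex. Take second differences of step $R$ in the direction $(1,v)$. Those of $\widetilde\Psi$ are $O(R^{1-\sigma})$ by \eqref{tilde}. Those of $\Psi_U$ are at least $-CR^{1-\sigma}$ by Proposition~\ref{prop:convex}. Hence $k_\pm$ are affine, and \eqref{nonrad} follows from \eqref{tilde}.

Finally, $|\nabla\phi_k|^2\to\Delta\widetilde\Psi=|\nabla U|^2$ in distributions. So $\nabla\phi_k\to\nabla U$ in $L^2_{\rm loc}(\R^2)$, and \eqref{char} upgrades this to convergence at each fixed time.
\end{proof}

\section{Virial estimate for the tail}\label{sec:tail}

In this section $U$ is non-radiative with velocity $v$, and $\omega=U(t,+\infty)$ is massless. The symbols $\Psi,e,n$ refer to $U$. We put
\[
u=U-\omega,\qquad \alpha=\frac2{q-1},\qquad a=\frac{q+3}{q-1}.
\]
A \emph{sector} is a closed cone with vertex at the origin that is contained in $\{x>vt\}\cup\{0\}$.

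\begin{lemma}\label{lem:sector}
The constant $h_0$ in \eqref{nonrad} vanishes. Moreover, $u\to0$ and $\nabla\Psi\to0$ as $|z|\to\infty$ in every sector.
\end{lemma}

\begin{proof}
Let $x\to+\infty$ in \eqref{nonrad}. By our normalization of $\Psi$ we get $h_0R=O(R^{1-\sigma})$, so $h_0=0$. Consequently $\Psi(t,x)=\Psi(0,x-vt)+O(1+|t|^{1-\sigma})$, and $\Psi=o(|z|)$ in sectors.

Fix a point $z_*$ of the half-plane $\{x>vt\}$. Take a rectangle $P$ in this half-plane, centered at $z_*$ and much wider than it is tall. Take a test function $\chi=\chi_1(t)\chi_2(x)\ge0$, supported in the half-plane and equal to $1$ on $P$, with $\chi_2\le1$ unimodal. By Lemma~\ref{lem:small}(b) and \eqref{traces}, as $R\to\infty$,
\[
\frac1R\iint_{RP}n\le\frac1R\iint\chi\Bigl(\frac zR\Bigr)(\Psi_{xx}+C_0\Delta\Psi)=\iint(\chi_{xx}+C_0\Delta\chi)(z)\,\frac{\Psi(Rz)}R\ud z\to0.
\]
So some time slice of $RP$ has energy $o(1)$. By Lemma~\ref{lem:small}(a), $\dist(U(Rz),\V)\to0$ uniformly for $z$ near $z_*$. By compactness and connectedness, $U\to\omega$ in sectors.

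Far out in a sector we therefore have $W(U)\ge0$. There $\Psi$ is convex in $x$, and $|\Psi_t|\le-\Psi_x$. Together with $\Psi=o(|z|)$ in a slightly larger sector, this gives $\nabla\Psi\to0$.
\end{proof}

We now apply a Lorentz transformation to reduce to $v=0$. It preserves \eqref{nonrad}, the conclusions of Lemma~\ref{lem:sector}, and the bound on $\|U\|_{L^\infty}$. We use nothing else about $U$ in the new frame. Let
\[
\E(t,x)=-\Psi_x(t,x)=\int_x^\infty e(t,y)\ud y.
\]

\begin{proposition}\label{prop:tail}
For every $K\ge1$ we have $|u(t,x)|\le C_Kx^{-\alpha}$ for $x\ge1$ and $|t|\le Kx$.
\end{proposition}

\begin{proof}
Let $0\le\eta\le1$ be smooth, supported in $(\frac12,4)$ and equal to $1$ on $[\frac34,3]$. Replacing $\eta$ by a high power, we may assume that $\eta+|\eta'|+|\eta''|\lesssim\eta^{2/(q+1)}$. All estimates below take place far out in a sector, where $|u|\le3\rho$. There, Young's inequality gives for $\lambda,\delta>0$ and $0\le\xi\le1$
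\begin{equation}\label{young}
\lambda^{-2}\xi^{2/(q+1)}u^2\le\delta\,\xi\,e+C_\delta\lambda^{-a-1}.
\end{equation}
Finite speed of propagation gives
\begin{equation}\label{speed}
\int_R^{2R}e(t_0,x)\ud x\le\frac4R\int_{|t-t_0|\le R/8}\int_{7R/8}^{17R/8}e\ud x\ud t.
\end{equation}

\medskip
\noindent{\it Step 1: A first rate of decay.} Multiply \eqref{positive}, with $w=0$, by $\chi=R^{-1}\eta(x/R)\eta(2+t/R)$. Integrating by parts and using \eqref{nonrad} and \eqref{young}, we find
\[
\iint\chi e\lesssim\Bigl|\iint\chi_{tt}\bigl(\Psi(t,x)-\Psi(0,x)\bigr)\Bigr|+R^{-a}\lesssim R^{-\sigma}.
\]
By \eqref{speed} and dyadic summation, $\E(0,R)\lesssim R^{-\sigma}$ for large $R$.

\medskip
\noindent{\it Step 2: A virial estimate along outgoing rays.} For $0<\eps\le\frac18$ and $R\ge R_0(\eps)$, set
\[
\lambda(t)=R+\eps|t|,\qquad \chi=\frac1\lambda\,\eta\Bigl(\frac x\lambda\Bigr),\qquad w=\sgn(t)\frac{\eps x}\lambda .
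\]
Then $|w|\le\frac12$ on the support of $\chi$. Consider the functional
\[
\mathcal I(t)=\int\eta(y)\,\Psi(t,y\lambda(t))\ud y.
\]
For $t\ne0$ we have $\mathcal I''=\int\chi D_w^2\Psi\ud x$. By Lemma~\ref{lem:sector}, $\mathcal I'(t)\to0$ as $t\to\pm\infty$. Hence
\[
\lim_{T\to\infty}\iint_{|t|\le T}\chi D_w^2\Psi=\mathcal I'(0-)-\mathcal I'(0+)=2\eps\int y\,\eta(y)\,\E(0,yR)\ud y\lesssim\eps\,\E(0,R/2).
\]

Now multiply \eqref{positive} by $\chi$, and move $\Box$ onto $\widetilde\chi=(1-w^2)\chi$. The boundary terms at $t=\pm T$ are $O(\lambda(T)^{-1/2})$. For $t\neq0$ we have $|\Box\widetilde\chi|\lesssim\lambda^{-3}\eta(x/\lambda)^{2/(q+1)}$. By \eqref{young}, this contributes at most
\[
\delta\iint_{|t|\le T}\chi e+C_\delta\int\lambda^{-a-1}\ud t\le\delta\iint_{|t|\le T}\chi e+C_\delta\eps^{-1}R^{-a}.
\]
The jump of $\partial_t\widetilde\chi$ at $t=0$ contributes at most
\[
C\eps R^{-2}\int_{R/2}^{4R}u(0,x)^2\ud x\lesssim\eps\,\E(0,R/2)+R^{-a}.
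\]
Taking $\delta$ small and $T\to\infty$, we obtain $\iint\chi e\lesssim\eps\,\E(0,R/2)+\eps^{-1}R^{-a}$. By \eqref{speed},
\begin{equation}\label{recursion}
\int_R^{2R}e(t_0,x)\ud x\le C\eps\,\E(0,R/2)+C\eps^{-1}R^{-a}\qquad\text{for }|t_0|\le\frac R{100\eps},
\end{equation}
where $C$ is independent of $\eps$.

\medskip
\noindent{\it Step 3: The critical rate.} Let $E_k=\E(0,2^k)$. Summing \eqref{recursion} with $t_0=0$ gives
\[
E_k\le C\eps\sum_{j\ge k-1}E_j+C_\eps2^{-ka}\qquad\text{for }k\ge k_0(\eps).
\]
For $\delta>0$ put $B_k=2^{-ka}+\delta2^{-k\sigma}$. Then $\sum_{j\ge k-1}B_j\le C_1B_k$, with $C_1$ depending only on $a$ and $\sigma$. By Step 1, the number $m_\delta=\sup_{k\ge k_0-1}|E_k|/B_k$ is finite. It satisfies $m_\delta\le CC_1\eps\,m_\delta+C_\eps'$. Fix $\eps$ small and let $\delta\to0$. We conclude that $\E(0,R)\lesssim R^{-a}$.

Insert this bound into \eqref{recursion}, now with $\eps=1/(100K)$, and sum over dyadic $R$. We get $\E(t,x)\le C_Kx^{-a}$ for $x$ large and $|t|\le Kx$. Finally,
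\[
|u(t,x)|^{(q+3)/2}\lesssim\int_x^\infty|u|^{(q+1)/2}|u_x|\lesssim\E(t,x),
\]
which proves the proposition.
\end{proof}

\section{Rigidity of non-radiative solutions}\label{sec:rigidity}

We use the following special case of the Liouville theorem of Merle and Zaag. Their hypothesis is a local $L^2$ version of the pointwise bound below.

\begin{theorem}[{\cite[Theorem 2]{MZ}}]\label{thm:MZ}
Let $q>1$, $\alpha=2/(q-1)$ and $0<\delta<1$. Let $f$ be a $C^1$ solution of $f_{\tau\tau}-f_{\xi\xi}=|f|^{q-1}f$ in the cone $\{\tau<-\delta|\xi|\}$, with $|f|+|\tau||\nabla f|\le C|\tau|^{-\alpha}$. Then either $f\equiv0$ or
\[
f=\pm\kappa_0(1-d^2)^{\alpha/2}(\tau_0-\tau+d\xi)^{-\alpha}
\]
for some $\tau_0\ge0$ and $|d|\le\delta$, where $\kappa_0^{q-1}=\alpha(\alpha+1)$.
\end{theorem}

\begin{proposition}\label{prop:rigid}
Let $U$ be non-radiative with velocity $v$, and suppose that at least one of the vacua $U(t,\pm\infty)$ is massless. Then $U$ is a constant vacuum, or $U(t,x)=H(\gamma(x-vt))$ for a soliton $H$.
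\end{proposition}

\begin{proof}
By reflection we may assume that $\omega=U(t,+\infty)$ is massless. We keep the notation and the Lorentz frame of Proposition~\ref{prop:tail}, and we show that $U$ is static.

\medskip
\noindent{\it Step 1: Integration from spatial infinity.} Let $\Gamma=\{x\ge|t|\}$, and define the positive operator
\[
\G g(z)=\frac12\iint_{z+\Gamma}g.
\]
It satisfies $(\partial_x^2-\partial_t^2)\G g=g$. By Proposition~\ref{prop:tail}, $|W'(U)|\lesssim x^{-\alpha-2}$ in sectors, so $\G[W'(U)]$ is defined on $\R^2$. The function $u-\G[W'(U)]$ is a continuous solution of the free wave equation. It tends to zero along every null half-line on which $x\to+\infty$, so it vanishes.

The first derivatives of $\G g$ are integrals of $g$ over the two sides of $z+\Gamma$. Hence $u\in C^1$ and $|\nabla u|\lesssim x^{-\alpha-1}$ in sectors. We may now differentiate under the integral, and we obtain
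\begin{equation}\label{volterra}
u=\G[W'(U)],\qquad \nabla u=\G[W''(U)\nabla u],
\end{equation}
as well as $|\nabla^2u|\lesssim x^{-\alpha-2}$ in sectors.

\medskip
\noindent{\it Step 2: Scaling limits.} By these bounds, the functions $u^\lambda(z)=\lambda^\alpha u(\lambda z)$, $\lambda\to\infty$, are precompact in $C^1_{\rm loc}(\{x>0\})$. Every limit $u^\infty$ solves
\[
(\partial_x^2-\partial_t^2)u^\infty=c_\omega|u^\infty|^{q-1}u^\infty.
\]
With $\tau=-x$ and $\xi=t$, the function $c_\omega^{1/(q-1)}u^\infty$ satisfies the hypotheses of Theorem~\ref{thm:MZ} for \emph{every} $\delta\in(0,1)$. Therefore $d=0$, and with $\kappa=\kappa_0c_\omega^{-1/(q-1)}$,
\begin{equation}\label{profiles}
u^\infty\equiv0\qquad\text{or}\qquad u^\infty=\pm\kappa(x+x_0)^{-\alpha},\quad x_0\ge0.
\end{equation}

Let $S(x)=\kappa^{-1}x^\alpha|u(0,x)|$ and $s\in(0,1)$. Suppose that $S(\lambda_k)=s$ with $\lambda_k\to\infty$. Then every limit of $u^{\lambda_k}$ is nonzero and has $(1+x_0)^{-\alpha}=s$. So $x_0>0$ and $\lambda_kS'(\lambda_k)\to\alpha sx_0/(1+x_0)>0$. Thus, for large $x$, the function $S$ can cross the level $s$ only upward. It follows that either $S\to0$ or $\liminf S>0$. Accordingly, either all scaling limits vanish or none of them does.

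\medskip
\noindent{\it Step 3: The tail is static.} Let $\Omega=\{x\ge R+|t|/2\}$ with $R$ large, and note that $\Omega+\Gamma\subset\Omega$.

Suppose first that all scaling limits vanish. Then $m=\sup_\Omega x^\alpha|u|$ is as small as we like. By \eqref{volterra}, for $(t,x)\in\Omega$,
\[
|u(t,x)|\lesssim m^q\int_0^\infty s\,(x+s)^{-\alpha-2}\ud s\lesssim m^qx^{-\alpha}.
\]
So $m\lesssim m^q$, and $u=0$ on $\Omega$.

Suppose next that no scaling limit vanishes. By \eqref{profiles} and the $C^1$ convergence, for $R$ large we have $W''(U)>0$ and $u_x\ne0$ on $\Omega$. In particular $u_x$ has a constant sign there. Moreover, the ratio $\varrho=u_t/u_x$ tends to zero at infinity in $\Omega$. By \eqref{volterra}, for $z\in\Omega$,
\[
\varrho(z)=\frac{\iint_{z+\Gamma}\varrho\,W''(U)|u_x|}{\iint_{z+\Gamma}W''(U)|u_x|}.
\]
If $\varrho\not\equiv0$, then $|\varrho|$ attains a positive maximum at some $z\in\Omega$. The formula forces $\varrho$ to be constant on the unbounded set $z+\Gamma$, which is impossible. Hence $u_t=0$ on $\Omega$.

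\medskip
\noindent{\it Step 4: Propagation to the whole plane.} In both cases, $U=H(x)$ on $\Omega$ for a solution $H$ of $H''=W'(H)$. Let $(x_-,\infty)$ be the maximal interval of existence of $H$, and let $z_0=(t_0,x_0)$ with $x_0>x_-$. The set $(z_0+\Gamma)\setminus\Omega$ is bounded. So on $z_0+\Gamma$ the difference
\[
U-H=\G[W'(U)-W'(H)]
\]
has compact support. Let $m(x)$ be the maximum of $|U-H|$ on the section of $z_0+\Gamma$ at position $x$. Then $m(x)\le C\int_x^\infty(y-x)m(y)\ud y$, and Gronwall's inequality gives $m=0$.

Thus $U=H$ for $x>x_-$. Since $U\in L^\infty$, we must have $x_-=-\infty$. In the original frame, \eqref{bounded} shows that $H(-\infty)\in\V$. So $H$ is a vacuum or a soliton.
\end{proof}

\section{Conclusion of the proofs of Theorems~\ref{thm:main} and~\ref{thm:one}}\label{sec:conclusion}

By a \emph{limit at $z_k$} we mean a function $U$ given by Proposition~\ref{prop:limits}. Let
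\[
Z(t)=\{x\in\R:\dist(\phi(t,x),\V)\ge\rho\},
\]
which is a compact set. For a soliton $H$, the corresponding set is a compact interval, and $\dist(H,\V)$ reaches at least $3\rho$ on it. We normalize $H$ so that this interval starts at $0$. Then $H'(0)\ne0$, and $H$ is determined by the value $H(0)$. There are finitely many normalized solitons. Let $D$ bound the lengths of their intervals.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:limits} and~\ref{prop:rigid}, every limit at $z_k$ is a constant vacuum or a traveling soliton. In the second case its velocity is $\lim x_k/t_k\in(-1,1)$, and the convergence is strong in the local energy norm. We use this repeatedly in arguments by contradiction.

\medskip
\noindent{\it Step 1: Locating the solitons.} A limit at points $x_k\in Z(t_k)$ is a soliton. Hence for every $R$ and all large $t$, two points of $Z(t)$ within distance $R$ are within distance $D+1$. So $Z(t)$ splits into finitely many groups of diameter at most $D+1$, whose mutual distances tend to infinity. Let $y_1(t)<y_2(t)<\cdots$ be their leftmost points.

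A limit at such leftmost points equals $H(\gamma(x-vt))$ with $H$ normalized. The convergence is locally uniform in space-time, and $H'(0)\ne0$. So for large $t$ and $|s|\le1$, each group at time $t$ continues to exactly one group at time $t+s$, with the same $H$, and conversely. Therefore the number $N$ of groups and the solitons $H_1,\dots,H_N$ are constant for large $t$. Moreover,
\begin{equation}\label{drift}
\sup_{|s|\le1}\Bigl|y_j(t+s)-y_j(t)-s\,\frac{y_j(t)}t\Bigr|\to0.
\end{equation}
Interpolating smoothly between integer times changes $y_j$ by $o(1)$, and it makes $y_j$ a $C^1$ function with $y_j'-y_j/t\to0$.

\medskip
\noindent{\it Step 2: Convergence of the velocities.} The limit points of $y_j(t)/t$ form an interval. Suppose that $y_j(t_k)/t_k\to v$. Since $t\frac{\mathrm d}{\mathrm dt}(y_j/t)\to0$, we have $y_j(t)/t\to v$ uniformly on $[t_k,2t_k]$. At all these times, $\int_{|x-y_j|\le D+1}|\nabla\phi|^2\gtrsim1$. By \eqref{traces} and \eqref{weak}, $v$ is an atom of $\mu$.

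A finite measure has only countably many atoms, so the interval is a single point $v_j$, and $|v_j|<1$. Thus $y_j'\to v_j$, and
\begin{equation}\label{local}
(\phi,\phi_t)(t,y_j(t)+\cdot)\to\bigl(H_j(\gamma_j\cdot),-v_j\gamma_jH_j'(\gamma_j\cdot)\bigr)\quad\text{in }H^1_{\rm loc}\times L^2_{\rm loc}.
\end{equation}

Between two consecutive groups, and beyond the outermost ones, $\phi$ stays within $\rho$ of a single vacuum. This gives the matching conditions for the $H_j$. A limit at points whose distance from all the $y_j$ tends to infinity is a constant vacuum. Together with \eqref{local}, this proves (i).

\medskip
\noindent{\it Step 3: No other energy stays inside the light cone.} Let $g$ be a smooth function with $g(s)=(s-\omega)^2$ for $|s-\omega|\le3\rho$, $\omega\in\V$. With $w=x/t$, set
\[
\mathcal Q=D_w^2\Psi-\tfrac\theta2(1-w^2)\Box g(\phi),\qquad\text{where}\quad\Box g(\phi)=g''(\phi)(\phi_t^2-\phi_x^2)-g'(\phi)W'(\phi).
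\]
Let $\chi\ge0$ be a test function supported in $\{|x|<t\}$. By \eqref{weak} for the first term of $\mathcal Q$, and by integration by parts for the second,
\begin{equation}\label{Q}
\lambda^{-1}\iint\chi(z/\lambda)\,\mathcal Q\ud z\to0\qquad\text{as }\lambda\to\infty.
\end{equation}

Consider the windows $|x-y_j(t)|\le R$, for large $R$. For a soliton traveling with velocity $v_j$, the quantity $D_{v_j}^2\Psi$ vanishes identically, and $\Box g(\phi)=-(1-v_j^2)\partial_x^2g(\phi)$. By \eqref{local}, the integral of $\mathcal Q$ over each window therefore converges as $t\to\infty$, to a number that tends to zero as $R\to\infty$. Outside the windows, \eqref{positive} gives $\mathcal Q\gtrsim e\ge0$ on the support of $\chi(\cdot/\lambda)$. So \eqref{Q} implies
\[
\lim_{R\to\infty}\limsup_{\lambda\to\infty}\ \lambda^{-1}\iint_{\text{outside the windows}}\chi(z/\lambda)\,e\ud z=0.
\]
Comparing with \eqref{weak} and \eqref{local}, we conclude that
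\[
\mu=\sum_{j=1}^N\gamma_jM(H_j)\,\delta_{v_j}\qquad\text{on }(-1,1).
\]

Now let $\max_j|v_j|<b<1$. By \eqref{fixed} and \eqref{local}, the energy in $\{|x|\le bt\}$ outside the windows tends to zero when first $t\to\infty$ and then $R\to\infty$. The energy density there equals $n$. Together with \eqref{local} and $y_j'\to v_j$, this proves (ii). Since $\int W(H_j)=\frac12M(H_j)$, it also gives
\[
\int_{|x|\le bt}W(\phi)\ud x\to\sum_j\frac{M(H_j)}{2\gamma_j}.
\]

\medskip
\noindent{\it Step 4: The radiation is outgoing.} Take a test function $\zeta\ge0$ that equals $1$ on $[b,2]$ and is supported in $(\max_j|v_j|,3)$, or in $(0,3)$ if $N=0$. On the support of $\zeta$, the measure $\mu$ is concentrated at $v=1$. By \eqref{fixed},
\[
\int\zeta\Bigl(\frac xt\Bigr)\Bigl(\tfrac12(\phi_t+\phi_x)^2+W(\phi)\Bigr)\ud x\to\int\zeta(v)(1-v)\ud\mu(v)=0,
\]
and $W(\phi)\ge0$ in this region. The region $x\le-bt$ is treated in the same way. The energy in $|x|\ge2t$ tends to zero by \eqref{exterior}. The derivatives of the soliton terms tend to zero in $L^2(|x|\ge bt)$. This proves (iii).
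\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Whenever $Z(t)\ne\emptyset$, let $y(t)=\min Z(t)$. We have $|\phi(t,x)-\omega_-|\le\rho$ for $x\le y(t)$. So every limit $U$ at points $(t_k,y(t_k))$ has the massless vacuum $\omega_-$ at its left end. By Propositions~\ref{prop:limits} and~\ref{prop:rigid}, $U=H(\gamma(x-vt))$ with $H$ normalized, $H(-\infty)=\omega_-$ and $v=\lim y(t_k)/t_k$.

In particular, if $Z(t)\ne\emptyset$ and $t$ is large, then $Z(t+s)\neq\emptyset$ for $|s|\le1$. Moreover,
\[
y(t+s)\le y(t)+s\,\frac{y(t)}t+o(1).
\]
Exchanging the roles of $t$ and $t+s$ gives the opposite inequality. So there are two cases.

In the first case, $Z(t)\ne\emptyset$ for all large $t$, and $y$ satisfies \eqref{drift}. Then $H$ is eventually constant. The interpolation at the end of Step 1 and the proof of \eqref{local} in Step 2 apply without change, and they give the second alternative of the theorem.

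In the second case, $Z(t)=\emptyset$ for all large $t$. Then every limit stays within $\rho$ of $\omega_-$, so it equals $\omega_-$ by Proposition~\ref{prop:rigid}. Hence $\|\phi(t)-\omega_-\|_{L^\infty}\to0$.
\end{proof}

\end{document}
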